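\documentclass[reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\a{\mathbf a}
\def\e{\varepsilon}
\def\d{\delta}
\def\La{\Lambda}
\def\H{\mathcal H}
\def\J{\mathcal J}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\step}[1]{\vskip6pt\noindent{\it #1}:}

\begin{document}

\title{Failure of long range scattering in the energy space\\ for critical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that modified scattering fails in the energy space, for every choice of phase correction, for the defocusing Schr\"odinger equation with nonlinearity $|u|^{2/d}u$ in dimensions $d=2,3$. Arbitrarily close in $H^1$ to any small, smooth, localized datum there are data whose entire mass concentrates on a set of velocities of Lebesgue measure zero. In fact, the asymptotic velocity distribution is purely singular continuous for generic data in the closure of the range of the modified wave operator. The proof uses a high order resonance to amplify weak waves arriving from far away.
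\end{abstract}

\section{Introduction}

When a nonlinearity is too strong for solutions to behave like free waves, one hopes that its effect is confined to a phase. For scattering critical Schr\"odinger and Hartree equations with small localized data, Hayashi and Naumkin \cite{HN} proved that this is so. Kato and Pusateri \cite{KP} derived the phase by a stationary phase argument in Fourier space, and proposed their method as a general approach to long range scattering. The expectation that long range effects change only the phase is widespread; see for instance \cite{CCH}.

These theorems assume smallness and spatial decay, and it is natural to ask whether either is needed for defocusing equations. Smallness has been removed for the cubic equation on the line by Deift and Zhou \cite{DZ}, and for the three dimensional Hartree equation by Xie \cite{Xie}. See \cite{GeO} for conditional results on the critical power. Spatial decay is not needed for ordinary scattering at or above the mass-critical power \cite{GV,Na,Do}. For the cubic equation on the line with $L^2$ data, Chen \cite{Ch} recently showed that a fixed asymptotic profile need not exist, although a generalized form of modified scattering survives.

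We prove that in dimensions two and three no phase correction can describe all finite energy solutions, even the small ones. What fails is the convergence of the \emph{modulus}. The equation is defocusing and has no solitons, and yet its solutions can send all their mass along a null set of rays.

\vskip5pt\noindent
{\bf Notations}: Throughout, $d\in\{2,3\}$ and
\[
p=2/d,\qquad r=1+p/2,\qquad \beta=7/9,\qquad F(z)=|z|^pz,\qquad \Phi_\tau(z)=e^{-i\tau|z|^p}z,\qquad D=t\partial_t .
\]
The real-linear differential of $F$ is $F'$, and $\|\cdot\|_q$ is the $L^q$ norm. The space $H^{m,l}$ has norm $\|\langle x\rangle^l\langle\nabla\rangle^m\cdot\|_2$. The ball of radius $R$ about the origin is $B_R$. The torus $\T=\R/2\pi\mathbb Z$ carries normalized measure.

\subsection{The problem}

We consider
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\Delta u=|u|^{2/d}u,\qquad u(0)=u_0\in H^1(\R^d).
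\end{equation}
This problem is globally well posed, and its flow is continuous in both the strong and the weak topology of $H^1$. It conserves the mass and the energy $E=\frac12\|\nabla u\|_2^2+\frac1r\int|u|^{2r}$; see \cite{Caz}. Ordinary scattering fails \cite{Ba}. Modified wave operators were constructed for small final states in \cite{Oz,GO}, and for large ones by Kawamoto and Mizutani \cite{KM} on the line and by Shen and Wu \cite{SW} in higher dimensions.

The weakest form of asymptotic completeness would say that for every solution there are $W\in L^2$ and \emph{some} real function $S$ with
\begin{equation}\label{ms}
u(t,x)=t^{-d/2}e^{iS(t,x)}W(x/t)+o_{L^2}(1).
\end{equation}
The corresponding statement in Fourier space, as in \cite{HN,KP}, is that $e^{iB(t,\xi)}\widehat u(t,\xi)$ converges in $L^2$ for some real $B$. We disprove both.

\subsection{Main ideas in the proof}

Take a solution with a smooth asymptotic profile $W$, and add to its data a distant wave packet of mass $\d^2$ which reaches the solution at a very late time. The packet leaves a fine ripple in $|W|$, of variance about $\d^2$. As in Kakutani's theorem on product measures \cite{Kak}, infinitely many ripples produce a singular measure if their variances have infinite sum. The masses of the packets, however, must have finite sum. We therefore need an amplifier with arbitrarily large gain.

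Our amplifier is a resonance in which one quantum of a weak wave and $2n-1$ quanta of the main wave turn into $2n$ quanta of two other weak waves. It exists for arbitrarily large $n$ because $F$ is not a polynomial. Left alone it does almost nothing, since the logarithmic phase correction itself detunes it.

To drive it we send in a fourth weak wave, whose intensity fluctuates by $N^{-1/2}$ at each of $N$ widely separated scales. In the variable $x/t$ this wave slows down and stops, and each scale gives the resonance a kick of size $N^{-1/2}$. The long intervals between kicks make the dynamics sensitive to the initial phase, and so that phase can be chosen to give all the kicks the same sign. The total effect is then of order $N^{1/2}$, at a cost independent of $N$.

We pass from this model to true solutions by solving backwards from $t=\infty$, and conclude with Baire's theorem.

Several tools come from elsewhere. The stability estimate adapts the modified energy of \cite{KM}. The use of a closed finite set of resonant frequencies follows \cite{CKSTT}, and the approximate solutions are those of weakly nonlinear geometric optics \cite{CDS}. The linearization about a constant was studied on the line in \cite{BV}. The selection of kicks combines a Melnikov integral with the idea of the anti-integrable limit \cite{AA}. The asymptotic velocity is constructed by convexity as in \cite{De}; for weighted data see \cite{CCH}. The final statement is modelled on Simon's theorem on generic singular continuous spectrum \cite{Si}.

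\subsection{Reformulation of \eqref{nls} and statement of results}

For $t>0$ write $u(t,x)=(it)^{-d/2}e^{i|x|^2/2t}v(t,x/t)$. Then \eqref{nls} becomes
\begin{equation}\label{veq}
\mathcal R(v):=iDv+\frac1{2t}\Delta v-F(v)=0 .
\end{equation}
With $\nabla_t=iy+t^{-1}\nabla$ we have $\|\nabla u\|_2=\|\nabla_tv\|_2$. Also $|\widehat u|=|e^{i\Delta/2t}v|$. Set
\[
\mathcal W=H^{8/5,0}\cap H^{0,1},\qquad A_W(t)=\Phi_{\log t}(W).
\]

\begin{pro}\label{wave}
For every $W\in\mathcal W$ there is a unique $H^1$ solution $u_W$ with $\|v_W(t)-A_W(t)\|_2=O(t^{-\beta})$. The map $W\mapsto u_W(0)$ is continuous from $\mathcal W$ to $H^1$. Its range contains all sufficiently small data in $H^{\sigma,0}\cap H^{0,\sigma}$, for any $\sigma>8/5$.
\end{pro}

The existence of such solutions for large $W$ is due to \cite{SW}. We include a proof because we need uniform estimates. Let $\mathcal X$ be the closure in $H^1$ of $\{u_W(0):W\in\mathcal W\}$. Our main result is the following.

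\begin{theo}\label{main}
Let $d=2$ or $3$. For all $u_0$ in a dense $G_\delta$ subset of $\mathcal X$, the measures $t^d|u(t,ty)|^2dy$ converge weakly as $t\to\infty$ to a measure $\mu$ of mass $\|u_0\|_2^2>0$, which has no atoms and is singular with respect to Lebesgue measure. Moreover
\begin{equation}\label{four}
\liminf_{t\to\infty}\int\min\big(1,|\widehat u(t,\xi)|^2\big)\,d\xi=0 .
\end{equation}
\end{theo}

\noindent{\bf Remarks}.
\begin{enumerate}
\item Singularity of $\mu$ implies that $|v(t)|\rightharpoonup0$ in $L^2$. Thus $u(t)$ is asymptotically orthogonal to every function $t^{-d/2}e^{iS(t,x)}W(x/t)$, and no part of its mass obeys \eqref{ms}. It also follows that $t^{d/2}\|u(t)\|_\infty\to\infty$. By \eqref{four}, $e^{iB}\widehat u$ has no limit in $L^2$ for any real $B$.
\item By proposition \ref{wave}, such data exist arbitrarily close in $H^1$ to zero, and to every small datum in $H^{2,0}\cap H^{0,2}$.
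\item We do not know whether $\mathcal X=H^1$. We make no claim about $d\geq4$, short range powers, or the Hartree equation.
\end{enumerate}

The theorem is deduced from the next proposition. It says that $\|W\|_1$ can be decreased at an arbitrarily small relative cost in the data.

\begin{pro}\label{key}
Let $K,R\geq1$ and $\gamma>0$. There are an integer $n$ and $c_*>0$ with the following property. Let $W\in C_c^\infty(B_R)$ satisfy $|W|<2K$. Let $B=B(y_0,\rho)$ be a ball such that $|W|>1/2K$ on the closure of $B^*=B(y_0,20n\rho)$. Then there are $W_j\in C_c^\infty(B_R)$ such that $u_{W_j}(0)\rightharpoonup u_W(0)$ in $H^1$ and
\begin{gather}
\big||W_j|-|W|\big|\le\frac1{4K}\mathbf 1_B+o(1)\quad\text{uniformly},\label{k1}\\
\limsup_{j\to\infty}\Big[\|u_{W_j}(0)-u_W(0)\|_{H^1}^2+\gamma\big(\|W_j\|_1-\|W\|_1\big)\Big]\le-c_*|B| .\label{k2}
\end{gather}
\end{pro}

Section \ref{s2} contains the stability estimates and the proof of proposition \ref{wave}. Theorem \ref{main} is deduced in section \ref{s3}. Proposition \ref{key} is proved in section \ref{s4}, using a lemma on ordinary differential equations which is established in section \ref{s5}.

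\section{Proof of proposition \ref{wave}}\label{s2}

Let $X$ be $\R^d$, a torus, or a point. Let $\nabla$ be a family of at most three constant vector fields on $X$, and $\Delta=\nabla\cdot\nabla$. A function $a(t,\cdot)$ on $X$ is called \emph{$(K,\eta)$-flat} on a time interval if there is a function $b$ such that, pointwise,
\[
|b|\le K,\qquad |a-b|+t^{-1/2}|\nabla b|+|iDb-F(b)|\le\eta .
\]

\begin{lem}\label{lin}
Given $K,\alpha>0$ there are $\eta,C>0$, independent of the vector fields, such that if $a$ is $(K,\eta)$-flat, then solutions of $iDe+\frac1{2t}\Delta e=F'(a)e$ satisfy
\[
\|e(t)\|_2\le C\max(t/t',t'/t)^\alpha\,\|e(t')\|_2 .
\]
\end{lem}

\begin{proof}
After averaging $b$ along the vector fields at scale $t^{-1/2}$, we may also assume $t^{-1}|\nabla^2b|\lesssim\eta$. Take small $\kappa,c>0$, let $\nu\in\{\kappa,1/\kappa\}$, and put
\[
P=-\frac{\Delta}{2t},\quad G=(\nu+P)^{-1},\quad g=\sqrt p\,(c^2+|b|^2)^{p/4-1/2}\,b,\quad \bar ge=\zeta_1+i\zeta_2 ,
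\]
with $\zeta_1,\zeta_2$ real. We write $\approx$ for equality up to errors with arbitrarily small coefficients, when $c$ is small in terms of $\kappa$ and $\eta$ is small in terms of $c$. Then
\[
iDe\approx Pe+|b|^pe+g\zeta_1,\qquad iDg\approx|b|^pg .
\]
If $h$ is a smooth function of $b$, then $[P,h]e=-t^{-1}\nabla\cdot(e\nabla h)+(2t)^{-1}e\Delta h$, so $G[P,h]\approx0$. Hence $GD\zeta_1\approx GP\zeta_2$ and $[G,h]\approx0$. By polynomial approximation, continuous functions of $G$ almost commute with continuous functions of $b$.

The energy
\[
\mathcal E=\langle(\kappa+P)Ge,e\rangle+\langle G\zeta_1,\zeta_1\rangle
\]
is equivalent to $\|e\|_2^2$, with constants depending on $K$ and $\kappa$. The term $g\zeta_1$ contributes $-2\langle(\kappa+P)G\zeta_1,\zeta_2\rangle$ to the derivative of the first summand. Since $DG=PG^2$, we get
\[
D\mathcal E\approx(\kappa-\nu)\langle PG^2e,e\rangle+\langle PG^2\zeta_1,\zeta_1\rangle-2\kappa\langle G\zeta_1,\zeta_2\rangle .
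\]
Up to negligible errors, $\kappa\langle G\zeta_2,\zeta_2\rangle\le C_K\mathcal E$ and $\langle PG^2\zeta_1,\zeta_1\rangle\le C_K\langle PG^2e,e\rangle$. The last term in $D\mathcal E$ is therefore $O_K(\sqrt\kappa\,\mathcal E)$. For small $\kappa$, the choice $\nu=\kappa$ gives $D\mathcal E\geq-2\alpha\mathcal E$, and the choice $\nu=1/\kappa$ gives $D\mathcal E\le2\alpha\mathcal E$.
\end{proof}

\begin{lem}\label{stab}
Given $K$ there is $\eta>0$, and given also $C_0$ there are $C_1,t_*$, such that the following holds. Let $a$ be $(K,\eta)$-flat on $[T_1,T_2]\times\R^d$ with $T_1\geq t_*$, and let $v-a\in C_tL^2\cap L^{2+2p}_{t,y}$ there. If
\[
\|\mathcal R(a)\|_2+\|\mathcal R(v)\|_2\le C_0t^{-\beta},\qquad\|(v-a)(T_2)\|_2\le C_0T_2^{-\beta},
\]
then $\|(v-a)(t)\|_2\le C_1t^{-\beta}$ on $[T_1,T_2]$. If the assumptions on $a$ hold on $[T_1,\infty)$, at most one $H^1$ solution satisfies $\|v-a\|_2=O(t^{-\beta})$.
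\end{lem}

\begin{proof}
Put $e=v-a$. Since $p\le1$, we have $F(a+e)-F(a)=F'(a)e+O(|e|^{1+p})$. On a block $[T/2,T]$ use the variables $-T/t\in[-2,-1]$ and $T^{1/2}y$. This gives a Schr\"odinger equation with bounded coefficients, and multiplies $L^2$ norms by $T^{d/4}$.

Suppose that $\epsilon_T:=\|e(T)\|_2+C_0T^{-\beta}\ll T^{-d/4}$. The exponent $2+2p$ is the diagonal Strichartz exponent. So the Strichartz estimates give $\|e\|_2\lesssim\epsilon_T$ on the block, and bound the nonlinear remainder in $L^1(dt/t;L^2)$ by $C(T^{d/4}\epsilon_T)^p\epsilon_T$. By Duhamel's formula and lemma \ref{lin} with $\alpha=1/10$, at the times $t=2^{-j}T_2$ we have
\[
\|e(t)\|_2\lesssim\sum_{T=2^{-i}T_2>t}(T/t)^{1/10}\big[C_0T^{-\beta}+(T^{d/4}\epsilon_T)^p\epsilon_T\big].
\]
As $\beta>d/4$, the first assertion follows by induction on $j$ when $t_*$ is large.

The difference of two solutions $a+e$ and $a+\tilde e$ solves the linearized equation up to $O((|e|+|\tilde e|)^p|e-\tilde e|)$. On each block this has relative size $T^{-p(\beta-d/4)}$, which is summable. Hence $\|(e-\tilde e)(t)\|_2\lesssim(T/t)^{1/10}T^{-\beta}\to0$ as $T\to\infty$.
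\end{proof}

Let $\Pi_t$ be convolution with an even $C_c^\infty$ mollifier at scale $t^{-1/2}$. For $0<\sigma<2$,
\begin{equation}\label{moll}
1-\Pi_t,\quad D\Pi_t,\quad t^{-1}\Delta\Pi_t\quad\text{are }O(t^{-\sigma/2})\text{ from }H^\sigma\text{ to }L^2\text{ and from }C^\sigma\text{ to }L^\infty .
\end{equation}
We also use the standard composition estimates (see \cite{RS})
\begin{equation}\label{comp}
\|F(h)\|\lesssim\|h\|,\qquad\|\Phi_\tau(h)\|\lesssim\langle\tau\rangle^2\|h\| .
\end{equation}
They hold in $H^\sigma$ for $1<\sigma<5/3$ and in $C^{5/3}$, with constants depending on $\|h\|_\infty$.

\step{Existence and uniqueness}
Let $|W|\le K$. By \eqref{comp}, $\|A_W(t)\|_{H^{8/5}}\le t^{1/100}$ for all $t\geq T$, if $T$ is large. Put $a=\Pi_tA_W$. By \eqref{moll} and the embedding $H^{8/5}\subset C^{1/10}$, we have $\|\mathcal R(a)\|_2\lesssim t^{-\beta}$, and $a$ is flat with $\eta\to0$ as $t\to\infty$.

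The solutions equal to $a$ at time $T_2$ have energy tending to $\frac12\|yW\|_2^2$ as $T_2\to\infty$. Take a weak limit. Lemma \ref{stab} gives a unique $u_W$, with $2E\le\|yW\|_2^2$. It also gives the uniform statement
\begin{equation}\label{unif}
\|A_W(t)\|_{H^{8/5}}\le t^{1/100}\ \text{ for }t\geq T\geq t_*(K)\quad\Longrightarrow\quad\|v_W-A_W\|_2\le C_Kt^{-\beta}\ \text{ for }t\geq T .
\end{equation}

\step{Energy and continuity}
For a cutoff $\chi$, an integration by parts shows that $\langle\nabla_tv_W,i\chi ya\rangle\to\int\chi|y|^2|W|^2$. Together with the upper bound on $E$, this gives
\begin{equation}\label{en}
2E=\|yW\|_2^2,\qquad\|\nabla_tv_W-iyA_W\|_2\to0 .
\end{equation}
The mass is $\|W\|_2^2$, and the potential energy is weakly lower semicontinuous. So whenever $u_{W_j}(0)\rightharpoonup u_W(0)$,
\begin{equation}\label{cost}
\limsup\|u_{W_j}(0)-u_W(0)\|_{H^1}^2\le\limsup\int\langle y\rangle^2\big(|W_j|^2-|W|^2\big).
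\end{equation}
If $W_j\to W$ in $\mathcal W$, then \eqref{unif} and uniqueness give the weak convergence. Continuity follows from \eqref{cost}.

\step{Small localized data}
We may assume $8/5<\sigma<5/3$. By \cite{HN}, small data in $H^{\sigma,0}\cap H^{0,\sigma}$ give solutions with $\|v\|_\infty\lesssim1$ and $\|v\|_{H^\sigma}=\|e^{-it\Delta/2}u\|_{H^{0,\sigma}}\lesssim t^\alpha$, where $\alpha$ tends to zero with the size of the data. By \eqref{moll} and \eqref{comp}, the function $W_t=\Phi_{-\log t}(\Pi_tv)$ satisfies
\[
\|DW_t\|_2\lesssim t^{2\alpha-\sigma/2},\qquad\|W_t\|_{H^\sigma}\lesssim t^{2\alpha}.
\]
By interpolation, $W_t$ converges in $H^{8/5}$ to some $W$, and $\|v-A_W\|_2=O(t^{-\beta})$. The pairing used for \eqref{en} shows that $yW\in L^2$. Hence $u=u_W$. \qed

\section{Proof of theorem \ref{main}}\label{s3}

\step{The velocity distribution}
For an $H^1$ solution define
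\[
Q_\varphi(t)=\int(\varphi-y\cdot\nabla\varphi)|v|^2+\nabla\varphi\cdot\Im(\bar v\,\nabla_tv)\,dy .
\]
For $\varphi\in C_c^\infty$ this equals $\frac d{dt}\big(t\int\varphi|v|^2\big)$. The virial identity reads
\[
Q_\varphi'=\frac1{t^3}\int\varphi_{jk}\Re(\partial_jv\,\partial_k\bar v)+\frac{p}{(p+2)t^2}\int\Delta\varphi\,|v|^{p+2}-\frac1{4t^3}\int\Delta^2\varphi\,|v|^2 .
\]
It also holds for the convex functions $\varphi_R=R^2(\langle y/R\rangle-1)\le|y|^2/2$. Convexity gives $Q_{\varphi_R}\le\frac12\|\nabla u\|_2^2\le E$.

Fix $\varphi\in C_c^\infty$. For all large $R$ we have $\pm\nabla^2\varphi\le C_\varphi\nabla^2\varphi_R$, with $C_\varphi$ independent of $R$. Therefore
\begin{equation}\label{tv}
\int_T^\infty|Q_\varphi'|\,dt\le C_\varphi\big(E-Q_{\varphi_R}(T)\big)+C_\varphi'T^{-2}\|u_0\|_2^2 .
\end{equation}
So $Q_\varphi$ has a limit, and $\int\varphi|v|^2$ has the same limit. The $H^1$ bound shows that the mass in $|x|\geq Rt$ is at most $C/R+o(1)$. Hence $|v|^2dy$ converges weakly to a measure $\mu$ of mass $\|u_0\|_2^2$.

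For $u=u_W$ we have $\mu=|W|^2dy$. By \eqref{en}, the right side of \eqref{tv} is then arbitrarily small if $R$ and then $T$ are large. For fixed $R$ and $T$ it is continuous in the data, as is $Q_\varphi(T)$. Consequently
\begin{equation}\label{cont}
u_0\mapsto\int\varphi\,d\mu\quad\text{is continuous in $H^1$ at every point }u_W(0).
\end{equation}

\step{Concentrated profiles are dense}
Fix $W_0\in C_c^\infty(B_R)$, $\gamma>0$ and $K>1+\|W_0\|_\infty$. On the set $\{W\in C_c^\infty(B_R):|W|<2K\}$ consider
\[
\mathcal F(W)=\|u_W(0)-u_{W_0}(0)\|_{H^1}^2+\gamma\|W\|_1 .
\]
Choose $W$ with $\mathcal F(W)\le\mathcal F(W_0)$ and $\mathcal F(W)<\inf\mathcal F+c_*/4K$. We claim that $O=\{1/K<|W|<K\}$ has measure at most $1/K$.

Otherwise, Vitali's theorem gives finitely many disjoint closed balls $B_i$ with $\overline{B_i^*}\subset O$ and total volume greater than $1/2K$. Apply proposition \ref{key} to each ball in turn, with $j$ large. By \eqref{k1} its hypotheses persist. The increments of the data tend weakly to zero, so the cross terms in $\mathcal F$ are negligible. By \eqref{k2}, $\mathcal F$ decreases by at least $c_*|B_i|/2$ each time. This contradicts the choice of $W$.

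Since $\mathcal F(W)\le\gamma\|W_0\|_1$, we have obtained
\begin{equation}\label{conc}
\|u_W(0)-u_{W_0}(0)\|_{H^1}^2\le\gamma\|W_0\|_1,\quad\big|\{|W|>\tfrac1K\}\big|\le\frac{1+\|W_0\|_1}K,\quad\int_{|W|\le1/K}|W|^2\le\frac{|B_R|}{K^2}.
\end{equation}

\step{Conclusion}
Let $\mathcal U_k$ be the interior, relative to $\mathcal X$, of the set of data with the following three properties.
\begin{itemize}
\item Some $\varphi\in C_c^\infty$ with $0\le\varphi\le1$ has $\int\varphi\,dy<2^{-k}$ and $\int(1-\varphi)\,d\mu<2^{-k}$.
\item Every atom of $\mu$ has mass less than $1/k$.
\item For some $t>k$, $\int\min(1,|\widehat u(t)|^2)<1/k$.
\end{itemize}
For $K$ large, the datum $u_W(0)$ in \eqref{conc} belongs to $\mathcal U_k$. For the first two properties use \eqref{cont}, applied to finitely many test functions. For the third use that $|\widehat u_W(t)|\to|W|$ in $L^2$.

Since $\gamma$ is arbitrary and $C_c^\infty$ is dense in $\mathcal W$, each $\mathcal U_k$ is dense. By Baire's theorem, $\bigcap_k\mathcal U_k\setminus\{0\}$ is a dense $G_\delta$ set. Its elements have the required properties; singularity of $\mu$ follows from the Borel--Cantelli lemma. \qed

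\section{Proof of proposition \ref{key}}\label{s4}

We choose a large even integer $n\geq4$ and then a small $\d>0$, both depending only on $K,R,\gamma$. Given $W$ and $B$, we let a frequency $\La$ tend to infinity, and $o(1)$ refers to this limit. Constants multiplying powers of $\d$ depend only on $K$ and $n$. We write $\La^{0+}$ for $C\La^\alpha$, where $\alpha$ can be made as small as we wish by decreasing $\d$. The number of derivatives used is bounded by an absolute constant. Put
\[
L=\La^{1/10000},\quad s=\frac{\La L}t=e^{-\tau},\quad t_1=\La^{1/12},\quad t_2=\frac\La{3\rho},\quad t_3=\La L^2,\quad t_4=\La^{200}.
\]

\step{The frequencies}
Let $\lambda=(2n-1-\sqrt2L/n\La)^{1/2}$ and
\[
k_1=\La(1+\lambda)e_1,\qquad k_2=\La(1-\lambda)e_1,\qquad k_3=\La(\sqrt2\,e_1+2^{1/3}e_2).
\]
For $\ell\in\mathbb Z^3$ put $k(\ell)=\sum\ell_jk_j$ and $\Omega(\ell)=|k(\ell)|^2-\sum\ell_j|k_j|^2$. Then $\Omega(\ell)=\La^2q(\ell)+O(\La L|\ell|^2)$, where, with $\ell_\pm=\ell_1\pm\ell_2$ and $\lambda_0=\sqrt{2n-1}$,
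\[
q(\ell)=\ell_+^2-2n\ell_++(2n-1)\ell_-^2+2\lambda_0\ell_-(\ell_+-1)+2\sqrt2\,\ell_3(\ell_++\lambda_0\ell_-)+(2+2^{2/3})(\ell_3^2-\ell_3).
\]
As $2n-1\equiv3\pmod4$, the numbers $1,\lambda_0,\sqrt2,\sqrt2\lambda_0,2^{2/3}$ are linearly independent over $\mathbb Q$. It follows that $q$ has exactly five zeros: $\ell^0=0$, the standard basis vectors $\ell^1,\ell^2,\ell^3$, and $\ell^4=(n,n,0)$. For other $\ell$, the number $q(\ell)$ is a nonzero algebraic integer in a fixed field of degree $12$, with conjugates $O(|\ell|^2)$. Hence
\begin{equation}\label{dio}
|q(\ell)|\gtrsim|\ell|^{-22}.
\end{equation}
We set $k_0=0$ and $k_4=k(\ell^4)=2n\La e_1$. Note that $\Omega(\ell^4)/2t=\sqrt2s$, and that $|k_i-k_j|\geq\La$ for $i\neq j$.

\step{Reduction to a problem on $\R^d\times\T^3$}
For functions $U(t,y,z)$ let
\[
\nabla_*=\sum_{j=1}^3k_j\partial_{z_j},\qquad\mathcal L=iD+\frac1t\nabla_*\cdot\nabla_y+\frac1{2t}\nabla_*^2,\qquad\mathbf ky=(k_j\cdot y)_{j=1}^3 .
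\]
Suppose that $U$ is bounded, is supported in $y$ in five balls of bounded radius, and satisfies
\begin{equation}\label{adm}
|\mathcal LU-F(U)|\lesssim t^{-\beta},\qquad U=U'+O(t^{-\beta}),\qquad\sup_z\|U'\|_{C^{5/3}_y}\le t^{1/100}.
\end{equation}
Then, by \eqref{moll} and \eqref{comp},
\begin{equation}\label{app}
v_{\rm app}(t,y)=(\Pi_tU)(t,y,\mathbf ky)\quad\text{satisfies}\quad\|\mathcal R(v_{\rm app})\|_2\lesssim t^{-\beta},
\end{equation}
and $v_{\rm app}$ differs from $U(t,y,\mathbf ky)$ by $O(t^{-\beta})$. Here $\Pi_t$ acts in $y$ only. We shall construct such a $U$ on $[t_1,t_3]$ and on $[t_3,t_4]$.

\step{The resonant system}
For $\a=(a_0,\dots,a_4)\in\mathbb C^5$ let $U_\a(z)=\sum a_je^{i\ell^j\cdot z}$. Let $F_\ell(\a)$ be the Fourier coefficients of $F(U_\a)$. Then
\[
F_j:=F_{\ell^j}=\partial H/\partial\bar a_j,\qquad H(\a)=\frac1r\int_{\T^3}|U_\a|^{2r}dz .
\]
The function $H$ depends only on the moduli $|a_j|$ and on $\arg(a_0^{2n-1}a_4\bar a_1^n\bar a_2^n)$. So the flow $i\dot a_j=F_j$ conserves
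\begin{equation}\label{inv}
|a_1|^2+n|a_4|^2,\qquad|a_2|^2+n|a_4|^2,\qquad|a_0|^2+|a_1|^2+|a_2|^2+|a_4|^2,
\end{equation}
as well as $|a_3|$ and $H$. With $Z_j=z_j+|k_j|^2/2t$,
\[
\mathcal L(he^{i\ell\cdot Z})=\Big(iDh+\frac itk(\ell)\cdot\nabla h-\frac{\Omega(\ell)}{2t}h\Big)e^{i\ell\cdot Z}.
\]
This leads to the transport system
\begin{equation}\label{tr}
iDa_j+\frac it\,k_j\cdot\nabla a_j=F_j(\a)+\sqrt2s\,a_4\mathbf 1_{j=4},\qquad j=0,\dots,4 .
\end{equation}

To describe the amplifier, let $w\in[1/2K,2K]$ and $I_*=1/2n$. Parametrize a level set of \eqref{inv} by
\begin{equation}\label{red}
\begin{gathered}
|a_1|^2=|a_2|^2=n\d^2I,\qquad|a_4|^2=\d^2(1-I),\qquad|a_0|^2=w^2-(2n-1)\d^2(I-I_*),\\
\phi=\arg(a_0^{2n-1}a_4\bar a_1^n\bar a_2^n)-\sqrt2s .
\end{gathered}
\end{equation}
When $|a_3|^2=\d^2m$, write $\d^{-2}H=\H(I,\phi+\sqrt2s,m)$. Suppose that $m=m(Y+s)$ is prescribed, and drop the transport terms from the other four equations. With dots denoting $d/d\tau$, we get
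\begin{equation}\label{ode}
\dot I=-\partial_\phi\H,\qquad\dot\phi=\partial_I\H,\qquad\H=\H\big(I,\phi+\sqrt2s,m(Y+s)\big).
\end{equation}
Let $\bar\omega$ be the mean of $\partial_I\H(I_*,\phi,m(Y))$ over $(\phi,Y)\in\T^2$.

\begin{lem}\label{amp}
If $\d$ is small in terms of $K$ and $n$, there are a smooth function $m:\T\to[1,3]$, an open set $\mathcal G\subset\T$ of measure greater than $3/4$, and a time $\tau_1$, such that for all $w\in[1/2K,2K]$:
\begin{enumerate}
\item[(a)] For all $Y$ and $\phi_*$, \eqref{ode} has a unique solution with $(I,\phi)=(I_*,\phi_*+\bar\omega\tau)+O(e^\tau)$ as $\tau\to-\infty$. It depends continuously on $(w,Y,\phi_*)$.
\item[(b)] If $Y\in\mathcal G$, then for some $\phi_*$ this solution stays in $1/4n<I<3/4$, and $|I-1/2|<1/20$ for $\tau\geq\tau_1$.
\end{enumerate}
\end{lem}

We postpone the proof to section \ref{s5}. Increasing $\tau_1$, we may assume that $e^{-\tau_1}\|m\|_{C^1}\le\d^4$.

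Take $w=|W(y)|$. The conditions in (b), imposed only up to time $\tau_1$, are open. So there is a finite disjoint union $\mathcal C$ of closed boxes in $B(y_0,\rho/2)\times\T$, of relative measure at least $1/2$, on each of which one constant $\phi_*$ satisfies them. Extend these constants to a smooth function $\phi_*(y,Y)$.

\step{The incoming waves, $t_1\le t\le t_2$}
From now on $Y=2^{-1/3}Ly_2$. Fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $B(y_0,3\rho/4)$. Put $\chi_j=\chi(y+k_j/t)$ and
\[
b_1=\frac{\d\chi_1}{\sqrt2},\qquad b_2=\frac{\d\chi_2}{\sqrt2},\qquad b_3=\d\chi_3\sqrt{m(Y+s)},\qquad b_4=\d\chi_4\sqrt{1-I_*}.
\]
Each $b_j$ is constant along the $j$-th characteristics of \eqref{tr}. Their supports are disjoint for $t\le t_2$.

When at most one of $a_1,\dots,a_4$ is nonzero, each $F_j$ is $a_j$ times a real function of the moduli. We can therefore solve \eqref{tr} for $t\le t_2$ with $|a_0|=|W|$ and $|a_j|=b_j$, by integrating each equation separately along its characteristics. We require $a_0=A_W$ before the packets meet $B_R$, and
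\[
a_j(t_2)=b_j\quad(j=1,2,3),\qquad a_4(t_2)=b_4e^{i\psi}.
\]
The phase $\psi$ is chosen below and does not affect $a_0$ for $t\le t_2$. It will be a smooth function of $(y,Y)$ with derivatives $O(\log\La)$.

The packets meet $B_R$ only during an interval of bounded length in $\log t$, and $F_j\in C^{5/3}$. Hence
\begin{equation}\label{hol}
\|\a(t)\|_{C^{5/3}}\lesssim L^2 .
\end{equation}
In $B^*$ the nonlinearity is smooth, because $|a_0|\gg\d$. There $\a(t_2)$ is a smooth function of $(y,Y)$, with derivatives bounded by powers of $\log\La$.

\step{Amplification, $t_2\le t\le t_3$}
We solve \eqref{tr} forward from $t_2$. By finite speed of propagation, $a_1,\dots,a_4$ stay supported in $B'=B(y_0,13n\rho)$. Outside $B'$, the function $a_0$ solves $iDa_0=F(a_0)$.

As long as $a_1,\dots,a_4$ are small, solutions of the linearization of \eqref{tr} in $B^*$ obey
\begin{equation}\label{sup}
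\|e(t)\|_\infty\lesssim(t/t')^\alpha\|e(t')\|_\infty,\qquad t\geq t',
\end{equation}
with $\alpha$ as small as we wish. Indeed, the linearization at $(a_0,0,0,0,0)$ is diagonal. Its zeroth component is covered by lemma \ref{lin} with $X$ a point, and the others are transported and multiplied by phases. The remaining coefficients are small and are absorbed by Duhamel's formula. Differentiating \eqref{tr} and using induction, we obtain in $B^*$
\begin{equation}\label{der}
|\nabla^i\a|\le L^i\La^{0+},\qquad|\partial_{y_1}\a|\le\La^{0+}.
\end{equation}
In particular \eqref{hol} persists. The estimates which follow give $|a_j|=O(\d)$ for $j\geq1$, and so justify the smallness assumption by continuity.

We always have $|a_3|=b_3$. The equations for $\mathbf x=(a_0,a_1,a_2,e^{-i\sqrt2s}a_4)$ involve transport only in $y_1$. Their right sides depend smoothly on the two angles $\sqrt2s$ and $Y+s$. Let $\bar{\mathbf x}$ solve the system averaged over these angles, with the same data at $t_2$. The averaged Hamiltonian depends only on the moduli. Hence $\bar{\mathbf x}$ has moduli $(|W|,b_1,b_2,b_4)$, its phases are explicit integrals, and $|\partial_{y_1}\bar{\mathbf x}|\lesssim\log\La$.

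Since $\sqrt2$ is Diophantine, the two vector fields differ by $\partial_sG$, where $G$ is smooth and bounded together with its derivatives. As $D=-s\partial_s$, the function $\bar{\mathbf x}-G/s$ solves the unaveraged system up to $O(s^{-1}+L^{-1}\log\La)$. By \eqref{sup}, for some constant $s_0$,
\begin{equation}\label{av}
|\mathbf x-\bar{\mathbf x}|\lesssim s^{-1}+L^{-1/2}\qquad\text{for }s\geq s_0 .
\end{equation}

By \eqref{der}, the transport terms in the equations for $\mathbf x$ are $O(sL^{-3/4})$. Their integral over $s\le L^{1/2}$ with respect to $dt/t$ is $o(1)$. Combined with \eqref{av} at $s=L^{1/2}$, this shows that for $s\le L^{1/2}$ the quantities \eqref{inv} equal
\begin{equation}\label{inv2}
n\d^2\chi^2,\qquad n\d^2\chi^2,\qquad|W|^2+(2-I_*)\d^2\chi^2
\end{equation}
up to $o(1)$. This proves the bound $|a_j|=O(\d)$.

For $y\in B$ and bounded $\tau$, integrating the phases shows that the angle $\phi$ of $\bar{\mathbf x}$ is
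\[
\psi(y-k_4/t_2)+\phi^\sharp(y,Y)+\bar\omega(y)\tau+o(1).
\]
Here $\phi^\sharp$ is independent of $\psi$ and has derivatives $O(\log\La)$. The function $\bar\omega(y)$ is the frequency $\bar\omega$ of lemma \ref{amp} wherever $\chi=1$. We define $\psi$ by
\[
\psi(y-k_4/t_2)=\phi_*(y,Y)-\phi^\sharp(y,Y).
\]
Now let $\La\to\infty$ along any sequence of points with $(y,Y)$ converging in $\mathcal C$. By \eqref{inv2} and the bound on the transport terms, every limit of $(I,\phi)$ solves \eqref{ode}. By \eqref{av}, it is the solution in lemma \ref{amp}(a). Hence $|I(\tau_1)-1/2|<1/20$ for $(y,Y)\in\mathcal C$ and $\La$ large.

At these points, $H$ and $\mathcal N=\sum_{j=0}^4|a_j|^2$ vary by $O(\d^4)$ after time $\tau_1$. Taylor's formula gives
\[
H=\frac1r\mathcal N^r+(r-1)\mathcal N^{r-1}\sum_{j\geq1}|a_j|^2+O(\d^4),
\]
so $I$ varies by $O(\d^2)$. In summary, at time $t_3$,
\begin{gather}
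|a_j|\le C\d\mathbf 1_B+o(1)\quad(j\geq1),\qquad\big|\mathcal N-|W|^2\big|\le5\d^2\mathbf 1_B+o(1),\label{out1}\\
|a_1|^2\geq n\d^2/3\quad\text{on a set }B_\La\subset B\text{ with }|B_\La|\geq|B|/20 .\label{out2}
\end{gather}

\step{The approximate solution on $[t_1,t_3]$}
Set
\begin{equation}\label{cor}
U=U_\a(Z)-\frac{2t}{\La^2}\sum_{q(\ell)\neq0}\frac{F_\ell(\a)}{q(\ell)}e^{i\ell\cdot Z}.
\end{equation}
Near each point one of two cases occurs. In the first, $|a_0|$ dominates, so that $F(U_\a)$ is smooth and \eqref{dio} applies. In the second, at most one $a_j$ with $j\geq1$ is nonzero. Then only multiples of $\ell^j$ occur, and $|q(\ell)|\gtrsim|\ell|^2$ for those in the sum. Also $\sum|F_\ell|$ and $\sum|\partial_{\a}F_\ell|^2$ are bounded, because $F\in C^1$. In both cases the correction in \eqref{cor} is $O(t/\La^2)$, and
\[
|\mathcal LU-F(U)|\lesssim\frac t{\La^2}\Big(1+|D\a|+\frac\La t|\nabla\a|\Big)+\frac L\La\lesssim\frac{L^2}\La .
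\]
Together with \eqref{hol}, this gives \eqref{adm} on $[t_1,t_3]$.

\step{The approximate solution on $[t_3,t_4]$}
For each fixed $y$, let $U^0$ solve
\begin{equation}\label{tor}
iDU^0+\frac1{2t}\nabla_*^2U^0=F(U^0)\quad\text{on }\T^3,\qquad U^0(t_3)=U_{\a(t_3)}(Z).
\end{equation}
For $y\notin B'$ it is independent of $z$. Let $y\in B^*$, and put $h=t/\La^2$ and $\d'=\max_{j\geq1}|a_j(t_3,y)|=O(\d)$. Fix a large integer $k$.

Let $\tilde\a$ continue $\a(t_3,y)$ by \eqref{tr} without the transport terms. By \eqref{inv}, $\tilde a_j=O(\d')$ for $j\geq1$. The argument for \eqref{out2} applies to $\tilde a_1$ at all later times. For $h\le1$, formula \eqref{cor} with $\tilde\a$ solves \eqref{tor} up to $O(\d'h)$ in $H^k(\T^3)$. Linearize about $\tilde a_0$, which is flat and independent of $z$, so that lemma \ref{lin} holds in $H^k$. The other terms have coefficients $O(\d)$, and Gronwall's inequality gives
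\begin{equation}\label{pre}
\|U^0-U_{\tilde\a}(Z)\|_{H^k}\lesssim\d'h,\qquad h\le1 .
\end{equation}

For $h\geq1$ we claim that, with $\alpha$ as small as we wish,
\begin{equation}\label{post}
\|\nabla_zU^0\|_{H^{k-1}}\lesssim\d'h^\alpha,\qquad\big|D|U^0|\big|\lesssim\d'h^{-1/2}.
\end{equation}
Assume the weaker bound $\|\nabla_zU^0\|_{H^{k-1}}\le\d^{1/2}h^{1/4}$. The coefficients of $t^{-1}\nabla_*^2$ are $O(1/h)$. So $U^0$ is flat, and $|U^0|$ stays within $O(\d^{1/2})$ of $|W(y)|$.

First regard the equations for the derivatives of order at most $k-4$ as ordinary differential equations at fixed $z$. The dispersive term is then a source of size $O(\d^{1/2}h^{-3/4})$. Lemma \ref{lin} on a point, and induction on the order, bound these derivatives in $L^\infty$ by an arbitrarily small power of $h$.

Next use lemma \ref{lin} on $\T^3$ for the derivatives of order at most $k$. In each product of lower order derivatives, estimate the highest factor in $L^2$ and the others in $L^\infty$. Induction gives the first bound in \eqref{post}, which closes the bootstrap. The second bound follows from \eqref{tor}.

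Write $V=\mathcal O(\epsilon)$ if $|\nabla_y^i\nabla_z^lV|\le\epsilon L^i\La^{0+}$ on $[t_3,t_4]\times B^*\times\T^3$. Differentiating \eqref{tor} in $y$, and using \eqref{der}, lemma \ref{lin} and Sobolev's inequality in $z$, we get $U^0=\mathcal O(1)$. In the same way, the linearization of \eqref{tor}, with zero data and a source $\mathcal O(\epsilon)$, has a solution $\mathcal O(\epsilon)$. A bounded number of derivatives is lost.

As $t\geq\La L^2$, the operator $t^{-1}\nabla_*\cdot\nabla_y$ gains a factor $L^{-1}$ in this notation. Thus $\mathcal LU^0-F(U^0)=\mathcal O(L^{-1})$. Suppose that $U=U^0+\mathcal O(L^{-1})$ has error $\mathcal O(L^{-i})$. Add to it the solution of
\[
iDV+\frac1{2t}\nabla_*^2V-F'(U^0)V=F(U)-\mathcal LU,\qquad V(t_3)=0 .
\]
The new error is $\mathcal O(L^{-i-1})$. All these corrections vanish for $y\notin B'$. After $2\cdot10^6$ steps we have a function $U=U^0+\mathcal O(L^{-1})$ satisfying \eqref{adm} on $[t_3,t_4]$. At time $t_3$ it differs from \eqref{cor} by $O(L^2/\La)$. Define
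\[
W_\La(y)=\Phi_{-\log t_4}\big(U(t_4,y,\mathbf ky)\big).
\]
This function is supported in $\operatorname{supp}W$, and $\|W_\La\|_{C^{5/3}}\lesssim\La^{1.7}$. By \eqref{out1}, \eqref{pre} and \eqref{post}, it satisfies \eqref{k1} if $\d$ is small.

\step{The size of the ripple}
Let $c(y)$ be the $\ell^1$-th Fourier coefficient of $|U(t_4,y,\cdot)|$. We claim that
\begin{equation}\label{rip}
|c(y)|^2\geq c_Kn\d^2\qquad\text{for }y\in B_\La,
\end{equation}
where $c_K>0$ does \emph{not} depend on $n$.

Fix a small $h_1$ and a large $h_2$. Let $b$ solve $iDb=F(b)$, with $b=\tilde a_0$ at $h=h_1$. On $[h_1,h_2]$ we have $U^0=b(1+V)+O(\d^2)$, where $iDV+\frac1{2t}\nabla_*^2V=g\Re V$ and $g=p|b|^p$. The $\ell^1$-th coefficients $V_1$ and $V_2$ of $\Re V$ and $\Im V$ obey
\[
DV_1=\kappa V_2,\qquad DV_2=-(\kappa+g)V_1,\qquad\kappa=|k_1|^2/2t .
\]
By \eqref{pre}, at $h_1$ we have $(V_1,V_2)=\frac\zeta2(1,-i)+O(\d h_1)$, with $|\zeta|=|\tilde a_1|/|b|$.

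The Wronskian $\Im(V_1\bar V_2)$ is constant, and $|V_1|^2+\frac\kappa{\kappa+g}|V_2|^2$ decreases. So at $\kappa=1$ the real and imaginary parts of $(V_1,V_2)$ have length at most $C_K|\zeta|$, and determinant at least $|\zeta|^2/8$ in modulus.

As $\kappa\to0$, $V_2$ grows at most logarithmically and $V_1$ converges. The limit is a real linear form of the data at $\kappa=1$, which depends only on $g$, and continuously. This form is not zero. Otherwise all solutions would have $V_1=O(\kappa|\log\kappa|)$, and all Wronskians would vanish. Hence $|\lim V_1|\geq c_K'|\zeta|$.

Now $|U^0|=|b|(1+\Re V)+O(\d^2)$, and by \eqref{post} $|U^0|$ changes by $O(\d h_2^{-1/2})$ after $h_2$. Choose $h_1,h_2$ in terms of $K$ and $n$, and then $\d$ small. Then \eqref{rip} follows from \eqref{out2}.

In integrals of $|W_\La|$ and $|W_\La|^2$ we may replace $\mathbf ky$ by an independent variable $z\in\T^3$, with error $o(1)$. Indeed, by \eqref{post}, $|U(t_4)|$ is uniformly approximated by $|U^0|$ at a fixed large $h$. On $B^*$ this function has bounded $z$-derivatives, and its $y$-gradient is $O(L^2)$. Since $|k(\ell)|\gtrsim_\ell\La$ for $\ell\neq0$, we can integrate by parts in each Fourier mode.

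Mass conservation for \eqref{tor} gives $\int_{\T^3}|U(t_4)|^2=\mathcal N+o(1)$. Therefore, in $B^*$,
\[
\int_{\T^3}|U(t_4)|\le(\mathcal N-|c|^2)^{1/2}+o(1)\le|W|+\frac{\mathcal N-|W|^2-|c|^2}{2|W|}+o(1).
\]
By \eqref{out1} and \eqref{rip},
\begin{equation}\label{bal}
\begin{aligned}
\|W_\La\|_1-\|W\|_1&\le\Big(5K-\frac{c_Kn}{80K}\Big)\d^2|B|+o(1),\\
\int\langle y\rangle^2\big(|W_\La|^2-|W|^2\big)&\le5\langle R\rangle^2\d^2|B|+o(1).
\end{aligned}
\end{equation}

\step{Weak convergence of the data}
Let $u=u_{W_\La}$. It is bounded in $H^1$ uniformly in $\La$, by \eqref{en}. The bound on $\|W_\La\|_{C^{5/3}}$ lets us apply \eqref{unif} with $T=t_4$.

For $\d$ small and $\La$ large, the function $v_{\rm app}$ in \eqref{app} is $(3K,\eta)$-flat on each of $[t_1,t_3]$, $[t_3,\La^2]$ and $[\La^2,t_4]$. One takes $b=a_0$, $b=\tilde a_0$ and $b=U^0(t,y,\mathbf ky)$, respectively. Three applications of lemma \ref{stab} give
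\begin{equation}\label{sh}
\|v-v_{\rm app}\|_2\lesssim t^{-\beta},\qquad t_1\le t\le t_4 .
\end{equation}

For $t_1\le t\le\La^{1/2}$, the four packets lie in $|x|\geq\La/2$, where $x=ty$. The rest of $v_{\rm app}$ is $\Pi_tA_W$, which lies in $|x|\lesssim\La^{1/2}$. Apply \eqref{sh} at $t=\La^{1/2}$, and then the local mass identity with a cutoff at scale $\La$. This shows that the mass of $u$ in $\La/10\le|x|\le\La/3$ is $O(\La^{-1/2})$ for all $0\le t\le\La^{1/2}$.

Let $\zeta(x)$ be a cutoff at scale $\La$, equal to $1$ for $|x|\le\La/8$ and to $0$ for $|x|\geq\La/4$. The Gagliardo--Nirenberg inequality $\||f|^{1+p}\|_2\lesssim\|f\|_2^p\|\nabla f\|_2$, applied on the annulus, shows that $\zeta u$ solves \eqref{nls} up to $O(\La^{-p/4})$ in $L^2$. Hence
\[
\|\mathcal R(\zeta v)\|_2\lesssim t\La^{-1/6}\le t^{-\beta},\qquad1\le t\le t_1 .
\]
We apply lemma \ref{stab} once more, now with $a=\Pi_tA_W$. It gives $\|\zeta v-A_W\|_2\le Ct^{-\beta}$ on $[t_*,t_1]$, with $C$ and $t_*$ independent of $\La$. Every weak limit of $u$ is thus a solution with $\|v-A_W\|_2=O(t^{-\beta})$. By uniqueness, $u_{W_\La}(0)\rightharpoonup u_W(0)$.

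Finally, take $n$ so large that $\gamma(c_Kn/80K-5K)\geq5\langle R\rangle^2+1$. Then \eqref{cost} and \eqref{bal} give \eqref{k2} with $c_*=\d^2$. By the continuity in proposition \ref{wave}, we may replace $W_\La$ by a smooth approximation. This proves proposition \ref{key}, subject to lemma \ref{amp}. \qed

\section{Proof of lemma \ref{amp}}\label{s5}

We work in $1/8n\le I\le7/8$. All expansions in $\d$ hold together with their derivatives, uniformly in $w$.

\step{Expansion of the Hamiltonian}
Expand $|U_\a|^{2r}$ about $a_0$ by the binomial series. Write $N_j=|a_j|^2$ and $\Sigma=\sum_{j\geq1}N_j$. The part of $rH$ which does not depend on the angle is
\[
N_0^r+r^2N_0^{r-1}\Sigma+\tbinom r2^2N_0^{r-2}\Big(2\Sigma^2-\sum_{j\geq1}N_j^2\Big)+O(\d^6).
\]
The first terms which depend on the angle are multiples of $a_1^na_2^n\bar a_4$ and its conjugate. We obtain
\[
\H(I,\phi,m)=\mathcal A(I,m)+\d^{2n-1}\mathcal B(I,m)\cos\phi+O(\d^{4n}),
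\]
where
\begin{align*}
\partial_I\mathcal A&=(2n-1)(r-1)N_0^{r-1}\Big(1+r(r-2)\frac\Sigma{N_0}\Big)-\frac{r(r-1)^2}2N_0^{r-2}(nN_1+nN_2-N_4)+O(\d^4),\\
\mathcal B&=2\tbinom r{2n}\tbinom{2n}nw^{2r-2n-1}(nI)^n\sqrt{1-I}\,\big(1+O(\d^2)\big).
\end{align*}
Since $1<r<2$, we have $\binom r{2n}\neq0$, and
\begin{equation}\label{twist}
\partial_I\mathcal A=\omega+O(\d^2),\qquad\omega=(2n-1)(r-1)w^p,\qquad\partial_I^2\mathcal A\le-c\d^2 .
\end{equation}
For the last inequality, observe that the changes in $N_0$, in $\Sigma$ and in $nN_1+nN_2-N_4$ all decrease $\partial_I\mathcal A$ as $I$ increases.

The coefficient of $a_1^na_2^n\bar a_4|a_3|^2$ shows that $\partial_m\log|\mathcal B|=(r-2n)(r-1)\d^2w^{-2}+O(\d^4)$. Hence
\begin{equation}\label{nond}
\partial_m\log\Big|\frac{\mathcal B}{\partial_I\mathcal A}\Big|=\big(r-2n(r-1)\big)\d^2w^{-2}+O(\d^4),
\end{equation}
and the leading coefficient is nonzero for $n\geq4$.

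\step{The driving wave}
Take a large integer $N$, depending on $\d$, and then a much larger integer $M$. In this section $o(1)$ refers to $M\to\infty$. Put $\e=N^{-1/2}$ and
\[
\theta_j=M^jY,\qquad S_j=\e\sum_{l=1}^j\cos\theta_l,\qquad m(Y)=2+\tanh S_N,\qquad\mathcal G=\Big\{\max_j|S_j|<2\Big\}.
\]
As $M\to\infty$, the vector $(\theta_1,\dots,\theta_N)$ becomes equidistributed. By Kolmogorov's maximal inequality, $\mathcal G$ has measure at least $7/8-o(1)$.

Let $\mathbb E$ denote the average over independent uniform angles $\vartheta_l$, and define
\[
\H_j(I,\phi,S)=\mathbb E\,\H\Big(I,\phi,\,2+\tanh\big(S+\e\textstyle\sum_{j<l\le N}\cos\vartheta_l\big)\Big).
\]
Thus $\H_{j-1}(\cdot,S)$ is the mean of $\H_j(\cdot,S+\e\cos\vartheta)$ over $\vartheta$. The level curves of $\H_j(\cdot,S)$ are graphs over $\phi$. Let $\J_j(I,\phi,S)$ be the action, that is, the mean of $I$ with respect to $\phi$ on the level curve through $(I,\phi)$. Then
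\[
\J_j=I+\d^{2n-1}\frac{\mathbb E\,\mathcal B}{\mathbb E\,\partial_I\mathcal A}\cos\phi+O(\d^{4n-2}).
\]
For $|S|\le2$, Chebyshev's inequality bounds the average of $\tanh'$ from below, uniformly in $j$ and $N$. So \eqref{nond} gives
\begin{equation}\label{gS}
\partial_S\J_j=c_j(I,S)\big(\cos\phi+O(\d)\big),\qquad|c_j|\sim\d^{2n+1},
\end{equation}
with $c_j$ smooth. By \eqref{twist}, the frequency $\omega_j(J)$ of $\H_j(\cdot,S_j)$ satisfies $\omega_j=\omega+O(\d^2)$ and $\omega_j'\le-c\d^2$.

\step{Proof of (a)}
All our vector fields are bounded, and their Lipschitz constants in $x=(I,\phi)$ are $O(\d^2)$, hence at most $1/10$. Suppose that two of them differ by $\partial_sG(x,s)$, and that $\bar x$ solves the second equation. Then $\bar x-G(\bar x,s)/s$ solves the first up to $O(\|G\|_{C^1_x}e^\tau)$. By Gronwall's inequality, solutions with the same initial value satisfy
\begin{equation}\label{avg}
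|x-\bar x|\lesssim\|G\|_{C^1_x}\,e^\tau .
\end{equation}

Expand the field in \eqref{ode} in a Fourier series in the angles $\sqrt2s$ and $\theta_j+M^js$. The frequencies in $s$ are $\sqrt2\,i+\sum l_jM^j$, with integers $i$ and $l_j$. Each is either zero, which forces $i=0$, or at least $c/(1+|i|)$ in modulus. So the field differs from its mean by some $\partial_sG$, and $(I_*,\phi_*+\bar\omega\tau)$ solves the mean equation. Letting the initial time in \eqref{avg} tend to $-\infty$ gives existence. Uniqueness and continuity follow because the Lipschitz constant is less than $1$.

As $M\to\infty$, each frequency with $l\neq0$ tends to infinity in modulus. By dominated convergence, $\|G\|_{C^1_x}\lesssim\d^{2n-1}$ for $M$ large. In particular $x(0)=(I_*,\phi_*)+O(\d)$.

\step{Separation of the kicks}
Let $Y\in\mathcal G$, $T=\frac12\log M$ and $T_j=2jT$. On the interval $|\tau-T_j|\le T$ we may freeze the angles slower than $M^js$, and average over the faster ones. Freezing costs $O(M^{-1/2})$ in the equation.

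To average, write the oscillating part of the field as $\sum_{l>j}\partial_{\theta_l}G_l$, where $G_l$ does not depend on the angles faster than the $l$-th. Then use the correction $-\sum_lG_l/(M^ls)$. This also costs $O(M^{-1/2})$. Gronwall's inequality loses at most $M^{1/10}$. So, up to an error $O(M^{-2/5})$, the solution on this interval is governed by
\begin{equation}\label{mod}
\H_j\big(x,\,S_{j-1}+\e\cos(\theta_j+e^{-\tau'})\big),\qquad\tau'=\tau-T_j .
\end{equation}
Similarly, on $[0,T]$ it is governed by $\H_0(I,\phi+\sqrt2s,0)$.

Set $J_j=\J_j(x(T_j+T),S_j)$. Then $J_0=I_*+O(\d)$. We claim that, for $1\le j\le N$,
\begin{align}
\phi(T_j)&=\phi(T_{j-1})+2T\omega_{j-1}(J_{j-1})+O(1),\label{ph}\\
J_j&=J_{j-1}+\e\,\kappa_j(J_{j-1})\big[\sin(\phi(T_j)+\psi_j)+O(\d)\big]+O(\e^2)+o(1).\label{kick}
\end{align}
Here $\kappa_j\sim\d^{2n+1}$ is positive and uniformly Lipschitz, and $\psi_j$ depends only on $w$ and $Y$. The constants are independent of $j$, $N$ and $M$.

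To prove this, let $x$ follow \eqref{mod}. Let $x^0$ follow the autonomous Hamiltonian $\H_{j-1}(\cdot,S_{j-1})$, with $x^0=x$ at $\tau'=-T$. The difference of the two fields has mean zero and size $O(\e)$. By \eqref{avg} and Gronwall's inequality,
\begin{equation}\label{cl}
|x-x^0|\lesssim\e\min(e^{\tau'},e^{\tau'/4}).
\end{equation}
For $\tau'\geq0$, the Hamiltonian \eqref{mod} equals $\H_j(\cdot,S_j)$ up to $O(e^{-\tau'})$. So the action is within $O(e^{-\tau'})$ of its final value. The same is true on $[0,T]$ for $j=0$. These facts and \eqref{cl} for $\tau'\le0$ give \eqref{ph}.

Next let $g(\tau')=\partial_S\J_{j-1}(x^0(\tau'),S_{j-1})$. Differentiate in $S$ the identity which says that $\J_{j-1}$ is conserved by $\H_{j-1}$. It shows that the derivative of $\J_{j-1}$ along the field of $\partial_S\H_{j-1}$ equals $-\dot g$ at $x^0$.

Follow $\J_{j-1}(x,S_{j-1})$ for $\tau'<0$, and $\J_j(x,S_j)$ for $\tau'>0$. The jump at $\tau'=0$ is $\e g(0)\cos\theta_j+O(\e^2)$. Using \eqref{cl}, we find
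\[
J_j-J_{j-1}=\e\Big[g(0)\cos\theta_j-\int_\R\dot g(\tau')\big(\cos(\theta_j+e^{-\tau'})-\mathbf 1_{\tau'>0}\cos\theta_j\big)d\tau'\Big]+O(\e^2)+o(1).
\]
For $\tau'<0$, the terms of order $\e^2$ in the field have mean zero. One integration by parts therefore bounds their integral by $O(\e^2)$.

The bracket is bounded by $C\|g\|_{C^2}$. For $g=\cos(\phi_0+\omega\tau')$, substitute $\sigma=e^{-\tau'}$ and continue analytically the formula $\int_0^\infty\sigma^{z-1}\cos(\theta+\sigma)\,d\sigma=\Gamma(z)\cos(\theta+\pi z/2)$. The bracket then equals
\[
\omega\Im\Big[e^{i\phi_0}\,\Gamma(-i\omega)\cos\big(\theta_j-i\pi\omega/2\big)\Big].
\]
This is a sinusoid in $\phi_0$ with amplitude at least $\omega|\Gamma(i\omega)|\sinh(\pi\omega/2)>0$, and it is smooth in $\omega$. Now \eqref{gS} gives \eqref{kick}.

\step{Proof of (b)}
Choose $N$ so large that $\e\ll\d^{2n+1}$. We construct nested intervals $\mathcal I_j$ of values of $\phi_*$. On $\mathcal I_j$, the oscillation of $\phi(T_j)$ will be at most $5\pi$ and, if $j<N$, that of $\phi(T_{j+1})$ at least $4\pi$. The interval $\mathcal I_0=[0,4\pi]$ has these properties, by periodicity in $\phi$.

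Given $\mathcal I_{j-1}$, choose either sign. Let $\mathcal I_j$ be a subinterval whose image under $\phi(T_j)+\psi_j$ is a translate of $\pm[\pi/6,\pi/2]$ by a multiple of $2\pi$. By \eqref{ph} and the bound $\omega_{j-1}'\le-c\d^2$, the oscillation of $J_{j-1}$ on $\mathcal I_j$ is $o(1)$. By \eqref{kick},
\[
c\,\e\d^{2n+1}\le\pm(J_j-J_{j-1})\le C\e\d^{2n+1}\qquad\text{on }\mathcal I_j ,
\]
and the oscillation of $J_j$ there is at least $c\,\e\d^{2n+1}$. For $M$ large, \eqref{ph} then shows that the oscillation of $\phi(T_{j+1})$ is at least $4\pi$. This continues the induction.

Since $N\e\d^{2n+1}\gg1$, choosing the plus sign brings $J_j$ to within $O(\e)$ of $1/2$ in fewer than $N$ steps. After that we choose the signs so as to keep it there. For $\tau\geq\tau_1:=T_N+T$, the action changes by $o(1)$. Since $I$ differs from the action by $O(\d)$, every $\phi_*\in\mathcal I_N$ satisfies (b). \qed

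\begin{thebibliography}{99}\small

\bibitem{AA} S. Aubry and G. Abramovici. Chaotic trajectories in the standard map. The concept of anti-integrability. {\em Phys. D} 43 (1990).

\bibitem{BV} V. Banica and L. Vega. Scattering for 1D cubic NLS and singular vortex dynamics. {\em J. Eur. Math. Soc.} 14 (2012).

\bibitem{Ba} J. E. Barab. Nonexistence of asymptotically free solutions for a nonlinear Schr\"odinger equation. {\em J. Math. Phys.} 25 (1984).

\bibitem{CCH} R. Carles, K. Carrapatoso and M. Hillairet. Large-time behavior of compressible polytropic fluids and nonlinear Schr\"odinger equation. arXiv:2102.08640.

\bibitem{CDS} R. Carles, E. Dumas and C. Sparber. Multiphase weakly nonlinear geometric optics for Schr\"odinger equations. {\em SIAM J. Math. Anal.} 42 (2010).

\bibitem{Caz} T. Cazenave. {\em Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, AMS, 2003.

\bibitem{Ch} X. Chen. Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS. arXiv:2608.02534.

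\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. {\em Invent. Math.} 181 (2010).

\bibitem{DZ} P. Deift and X. Zhou. Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space. {\em Comm. Pure Appl. Math.} 56 (2003).

\bibitem{De} J. Derezi\'nski. Asymptotic completeness of long-range $N$-body quantum systems. {\em Ann. of Math.} 138 (1993).

\bibitem{Do} B. Dodson. Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation. For $d\geq3$: {\em J. Amer. Math. Soc.} 25 (2012). For $d=2$: {\em Duke Math. J.} 165 (2016).

\bibitem{GeO} V. Georgiev and T. Ozawa. On completeness of modified wave operators for defocusing NLS. arXiv:2509.15921.

\bibitem{GO} J. Ginibre and T. Ozawa. Long range scattering for nonlinear Schr\"odinger and Hartree equations in space dimension $n\geq2$. {\em Comm. Math. Phys.} 151 (1993).

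\bibitem{GV} J. Ginibre and G. Velo. Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations. {\em J. Math. Pures Appl.} 64 (1985).

\bibitem{HN} N. Hayashi and P. I. Naumkin. Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations. {\em Amer. J. Math.} 120 (1998).

\bibitem{Kak} S. Kakutani. On equivalence of infinite product measures. {\em Ann. of Math.} 49 (1948).

\bibitem{KP} J. Kato and F. Pusateri. A new proof of long range scattering for critical nonlinear Schr\"odinger equations. {\em Differential Integral Equations} 24 (2011).

\bibitem{KM} M. Kawamoto and H. Mizutani. Modified wave operators for the defocusing cubic nonlinear Schr\"odinger equation in one space dimension with large scattering data. arXiv:2506.01871.

\bibitem{Na} K. Nakanishi. Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2. {\em J. Funct. Anal.} 169 (1999).

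\bibitem{Oz} T. Ozawa. Long range scattering for nonlinear Schr\"odinger equations in one space dimension. {\em Comm. Math. Phys.} 139 (1991).

\bibitem{RS} T. Runst and W. Sickel. {\em Sobolev spaces of fractional order, Nemytskij operators, and nonlinear partial differential equations}. De Gruyter, 1996.

\bibitem{SW} J. Shen and Y. Wu. Modified wave operators for the critical long-range nonlinear Schr\"odinger equation. arXiv:2611.31754.

\bibitem{Si} B. Simon. Operators with singular continuous spectrum: I. General operators. {\em Ann. of Math.} 141 (1995).

\bibitem{Xie} M. Xie. Modified scattering for the 3D Hartree equation with singular external potentials. arXiv:2610.32939.

\end{thebibliography}

\end{document}
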